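\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pr}{\mathrm{prim}}
\newcommand{\Xb}{\overline{X}}
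\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ev}{ev}
\let\div\relax
\DeclareMathOperator{\div}{div}

\begin{document}

\title[Torsion zero-cycles on K3 surfaces over $p$-adic fields]{Torsion zero-cycles\\on K3 surfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we prove the non-archimedean Hodge-$\mathcal D$-conjecture for all K3 surfaces with good reduction over a $p$-adic field: up to a multiple, every divisor class on the reduction is the boundary of a higher Chow cycle. Furthermore, we show that the image of the $p$-adic regulator spans the Bloch--Kato subspace $H^1_g$. To this end, we construct higher Chow cycles by opening the triple points of rigid configurations of hyperplane sections into small triangles. As a consequence, the Chow group of zero-cycles of such a surface has no torsion prime to $p$, and for $p\ge5$ its whole torsion subgroup is finite. The finiteness carries over to abelian surfaces.
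\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1992, Mildenhall showed for the square of a modular elliptic curve that every divisor class on a good reduction is, up to a multiple, the boundary of an element of $K_1$ (cf.~\cite{Mi}). The local form of this property concerns a smooth projective surface $X$ over a finite extension $K$ of $\Q_p$ with good reduction $X_0$. It says that the boundary map
\[
\partial:\CH^2(X,1)\longrightarrow\Pic(X_0)
\]
has finite cokernel, and it is known as the non-archimedean analogue of Beilinson's Hodge-$\mathcal D$-conjecture. Together with the Tate conjecture for $X_0$, it controls the torsion prime to $p$ in the Chow group of zero-cycles $\CH_0(X)$. The $p$-primary torsion is controlled by a stronger property, namely that the $p$-adic regulator
\[
\reg_p:\CH^2(X,1)\otimes\Q_p\longrightarrow H^1\big(K,H^2(\Xb,\Q_p(2))\big)
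\]
has the Bloch--Kato subspace $H^1_g$ as its image (cf.~\cite{LS} and \cite{SSreg}).

The general finiteness theorems for torsion zero-cycles require $H^2(X,\O_X)=0$ (cf.~\cite{CT}). Some restriction is necessary. Asakura and Saito found surfaces of degree at least $5$ in $\P^3$ with good reduction and infinite torsion prime to $p$, and Asakura found quintics with infinite $p$-primary torsion (cf.~\cite{AS} and \cite{As}). This leaves the problem open for surfaces with trivial canonical bundle, for instance for quartics.

For these surfaces there are partial results. Spiess proved that $\partial$ has finite cokernel for products of two elliptic curves (cf.~\cite{Sp}). Sreekantan treated abelian surfaces under restrictions on the reduction and expressed the expectation that the statement holds for K3 surfaces (cf.~\cite[Section~8.3]{Sr1}); cycles on K3 surfaces of degree $2$ are constructed in \cite{Sr2}. The archimedean statement for general K3 surfaces is due to Chen and Lewis (cf.~\cite{CL}). These constructions on K3 surfaces rest on deformations of rational curves, which are hard to control when the reduction is supersingular. In the present paper, we establish both properties for every K3 surface with good reduction. We use no rational curves and make no assumption on the degree, the Picard number or the height of the reduction.

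We collect the necessary background in Section~\ref{pre-section} and construct the cycles in Section~\ref{cycle-section}. A smooth curve of genus $g$ on a K3 surface moves with $g$ parameters, and it takes $g$ equations to make a divisor on it torsion. Thus, a higher Chow cycle on a union of hyperplane sections is a zero of an analytic $1$-form on a power of the linear system. If three curves nearly pass through a common point, the small triangle between them contributes approximately a multiple of $h\,dh$ to this form, where $h=0$ is the condition for being concurrent. We give such triangles $p$-adically large weights. This pins the curves down, and the implicit function theorem provides a zero. In Section~\ref{reg-section} we see that small triangles do not affect the boundary, which leads to our first main result.

\begin{theorem}[cf.~Theorem~\ref{boundary-thm}]
For every K3 surface over $K$ with good reduction, the map $\partial$ has finite cokernel.
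\end{theorem}

Small triangles do affect the $p$-adic regulator. We express their contribution as an integral over the triangle and deduce that the image of $\reg_p$ contains $H^1_e$ for every K3 surface over $K$, whatever its reduction (cf.~Theorem~\ref{He-thm}). In Section~\ref{torsion-section} the two results are combined.

\begin{theorem}[cf.~Theorem~\ref{Hg-thm} and Theorem~\ref{torsion-thm}]
Let $X$ be a K3 surface over $K$ with good reduction. Then the image of $\reg_p$ is $H^1_g$, and $\CH_0(X)$ has no torsion prime to $p$. If $p\ge5$, the torsion subgroup of $\CH_0(X)$ is finite.
\end{theorem}

The condition $p\ge5$ is needed only to apply a criterion of Saito and Sato. Finally, Corollary~\ref{abelian-coro} extends the finiteness to K3 surfaces and abelian surfaces with potentially good reduction. We do not prove finiteness for other reduction types.

Several ingredients of the construction are classical. Normal functions on a linear system of a K3 surface are viewed as $1$-forms in the work of Donagi and Markman (cf.~\cite{DM}), and Voisin used their torsion values to study Chow groups (cf.~\cite{Vo}). The rigid configurations come from von Staudt's geometric addition and multiplication, and the use of large weights is the penalty method of the calculus of variations.

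\section{Preliminaries}\label{pre-section}

\subsection{The surface and its linear system}\label{linear-subsection}
In the whole paper, $K$ is a finite extension of $\Q_p$ and $X$ is a K3 surface over $K$ with a non-zero $2$-form $\sigma$. The $K$-points of a smooth variety form a $p$-adic manifold, and a function on it is called analytic if it is locally given by convergent power series. We say that $X$ has \emph{good reduction} if it has a smooth projective model $\X$ over $\O_K$. The special fibre $X_0$ is then a K3 surface over a finite field.

Let $L$ be a very ample line bundle on $X$. In the case of good reduction we assume that it is the restriction of a very ample line bundle on $\X$, with reduction $L_0$. We write $V:=H^0(X,L)$ and denote by $|L|\cong\P^g$ the space of lines in $V$. The group $G:=\PGL(V)$ with Lie algebra $\g$ acts on $|L|$. Let $C=\div(s)$ be a smooth member. Since $H^1(X,\O_X)=0$, the map
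\begin{equation}\label{residue-iso}
T_C|L|=V/Ks\longrightarrow H^0(C,\Omega^1_C),\qquad v\mapsto\omega_v:=\Res_C\frac{v\sigma}{s}
\end{equation}
is an isomorphism. We use the notation $\omega_v$ for local sections $v$ of $L$ as well.

Let $\cD$ be the sheaf of differential operators of order at most $1$ on $L$, and let $\cN$ be the normal bundle of the embedding given by $L$. We have exact sequences
\[
0\to\O_X\to\cD\to T_X\to0\qquad\text{and}\qquad 0\to\cD\to V^\vee\otimes L\to\cN\to0.
\]
Fix a finite affine cover $(U_u)$ of $X$. A section $\nu\in H^0(X,\cN)$ lifts to linear maps $\nu_u:V\to L(U_u)$. It vanishes at $P\in U_u$ if and only if $\nu_u(s)(P)=0$ for all $s\in V$ which vanish to order two at $P$. The difference $\nu_{u'}-\nu_u$ is a differential operator, whose symbol we call $\zeta_{uu'}$. Mapping $\nu$ to the class of the cocycle $\iota_{\zeta_{uu'}}\sigma$ gives an exact sequence
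\begin{equation}\label{normal-seq}
0\to\g\to H^0(X,\cN)\to H^1(X,\Omega^1_X)_\pr\to0,
\end{equation}
where the index denotes the orthogonal complement of $L$. Indeed, $H^0(X,T_X)$, $H^1(X,\O_X)$ and $H^1(X,L)$ vanish, and the connecting map $H^1(X,T_X)\to H^2(X,\O_X)$ is the contraction with $c_1(L)$.

By $K'$ we denote the compositum of all extensions of $K$ of degree at most $L^2$. It is a finite extension of $K$.

\subsection{Higher Chow cycles}
Elements of $\CH^2(X,1)$ are represented by sums $\sum(C_j,f_j)$, where $f_j$ is a non-zero rational function on an integral curve $C_j\subset X$ and $\sum\div(f_j)=0$. In the case of good reduction, the sum of the divisors of the $f_j$ on the closures of the $C_j$ in $\X$ is supported on $X_0$. Its class in $\Pic(X_0)$ is the boundary $\partial$ of the cycle. For $x\in K^\times$, the decomposable cycle $L\otimes x$ has boundary $\operatorname{ord}(x)L_0$.

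Under the norm map of a finite extension of $K$, the boundary is pushed forward and the regulator is corestricted. For $n\geq1$, the work of Bloch and of Merkurjev and Suslin gives an exact sequence
\begin{equation}\label{bloch-seq}
0\to\CH^2(X,1)/n\to NH^3(X,\Z/n(2))\to\CH_0(X)[n]\to0,
\end{equation}
compatible with the change of $n$. Its middle term is a subgroup of the finite group $H^3(X,\Z/n(2))$, and the first map is the cycle class map (cf.~\cite[Section~3]{CT}). This holds for any smooth projective surface over $K$. For a K3 surface and any prime $\ell$ we have
\[
H^3(X,\Q_\ell(2))=H^1\big(K,H^2(\Xb,\Q_\ell(2))\big),
\]
and the cycle class map defines the regulator $\reg_\ell$.

\subsection{Abelian integrals}
Let $C$ be a smooth projective curve over $K$ with Jacobian $J$. The logarithm $J(K)\to H^0(C,\Omega^1_C)^\vee$ has the finite group of torsion points as its kernel. For a divisor $Z$ of degree zero with rational coefficients we define $\int_Z\omega:=\langle\log[Z],\omega\rangle$.

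This integral is analytic when $C$ varies in a smooth family and $\omega$ and the points of $Z$ vary analytically. To see this, note that the formal logarithm of the relative Jacobian converges near each point of the zero section. By compactness of $J(K)$, a multiple of $[Z]$ lies in this region, and the same multiple works for nearby parameters. It follows as well that the integral between two sufficiently close points is obtained by integrating a power series term by term, locally uniformly in the family.

\subsection{Results from $p$-adic Hodge theory}\label{hodge-subsection}
For a de Rham representation $W$ we use the subspaces $H^1_e\subset H^1_f\subset H^1_g$ of $H^1(K,W)$ from \cite[Section~3]{BK}. The first one is the image of
\[
\exp:D_\dR(W)/F^0\to H^1(K,W).
\]
Let $E$ be a de Rham extension of $\Q_p$ by $W$, and suppose that $1$ has lifts $r\in D_\cris(E)^{\varphi=1}$ and $r_F\in F^0D_\dR(E)$. By the definition of $\exp$, the class of $E$ is then $\pm\exp(r-r_F)$.

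The $p$-adic \'etale cohomology of a smooth proper family is a de Rham local system, and the associated filtered connection is the relative de Rham cohomology (cf.~\cite[Theorem~8.8]{Sch}). The comparison is induced by natural maps of complexes, so it also applies to the total complex of a finite diagram of smooth proper families. We need the following theorem of Shimizu.

\begin{theorem}[\cite{Sh}]\label{shimizu}
Let $M$ be a de Rham local system on a smooth rigid variety over $K$ and let $t_0$ be a $K$-point. After a finite extension of $K$, it is horizontal semistable on a ball around $t_0$. In particular, the stalks $M_t$ at points of this ball are semistable, and the parallel transport $D_\dR(M_{t_0})\to D_\dR(M_t)$ is induced by an isomorphism of $(\varphi,N)$-modules $D_\st(M_{t_0})\to D_\st(M_t)$.
\end{theorem}

\section{Construction of higher Chow cycles}\label{cycle-section}

\subsection{Flows and their Abel--Jacobi forms}
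The notions of the next two subsections are used over $K$ and over $K'$.

\begin{definition}
A \emph{configuration} is a tuple $t=(C_1,\dots,C_r)\in|L|^r(K)$ of smooth curves. An \emph{edge} $(i,j,P)$ consists of two indices and a rational point $P$ at which $C_i$ and $C_j$ meet transversally. It contributes the divisor $P$ to $C_i$ and the divisor $-P$ to $C_j$. A \emph{flow} $a$ is a $\Q$-linear combination of edges for which the resulting divisor $Z_j$ on $C_j$ has degree zero for every $j$.
\end{definition}

Transversal intersection points vary analytically, so a flow extends to all nearby configurations. By \eqref{residue-iso} we obtain an analytic $1$-form $\alpha_a$ near $t$, given by
\[
\alpha_a(v_1,\dots,v_r):=\sum_{j=1}^r\int_{Z_j}\omega_{v_j}.
\]

\begin{lemma}\label{zero-cycle}
If $\alpha_a$ vanishes at $t$, there are an integer $N\ge1$ and rational functions $f_j$ on $C_j$ with $\div(f_j)=NZ_j$. They define a cycle
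\[
\xi(a,t):=\frac1N\sum_j(C_j,f_j)\in\CH^2(X,1)\otimes\Q,
\]
which is unique up to rational multiples of cycles $L\otimes x$.
\end{lemma}
\begin{proof}
Since \eqref{residue-iso} is surjective, we have $\log[Z_j]=0$. Hence, each $[Z_j]$ is torsion. The two contributions of an edge cancel on $X$, so $\sum Z_j=0$.
\end{proof}

\subsection{Triple points}
A \emph{triple point} $\tau=(C_1,C_2,C_3,P)$ consists of three smooth members of $|L|$ which meet pairwise transversally at a rational point $P$. We trivialize $L$ near $P$ and scale the equations $s_j\in V$ of the curves such that at $P$
\[
ds_1+ds_2+ds_3=0.
\]
We define $c_\tau\in K^\times$ by $\sigma(P)=c_\tau\,ds_1\wedge ds_2$. The section $s_1+s_2+s_3$ vanishes to order two at $P$. Therefore, for $\nu\in H^0(X,\cN)$ the number
\[
\nu(\tau):=\nu_u(s_1+s_2+s_3)(P)
\]
is well-defined. We call $\tau$ \emph{linear} if $s_1+s_2+s_3=0$, that is, if the curves lie in a pencil. In this case $\nu(\tau)=0$ for all $\nu$.

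For a nearby triple of curves $t$, with equations $s_j(t)$ depending analytically on $t$, there are three intersection points $P_{12},P_{23},P_{31}$ near $P$. The three edges form the \emph{triangle} $\Delta_\tau$, a flow with
\[
Z_1=P_{12}-P_{31},\qquad Z_2=P_{23}-P_{12},\qquad Z_3=P_{31}-P_{23}.
\]
We write $\alpha_\tau$ for its form and put $h_\tau(t):=s_3(t)(P_{12})$. The three points coincide exactly on the set $h_\tau=0$.

\begin{lemma}\label{triangle-lemma}
Let $\tau$ be a triple point.
\begin{enumerate}[(i)]
\item At $\tau$ we have $dh_\tau(w)=(w_1+w_2+w_3)(P)$. In particular, $dh_\tau\neq0$, and the derivative of $h_\tau$ along $x\in\g$ is $x(\tau)$.
\item Let $v_1,v_2,v_3$ be sections of $L$ near $P$ which depend analytically on $t$. Then the function $\sum_j\int_{Z_j}\omega_{v_j}$ vanishes at $\tau$, and its differential there is $-c_\tau(v_1+v_2+v_3)(P)\,dh_\tau$.
\item We have $\alpha_\tau=h_\tau\beta_\tau$ with an analytic $1$-form $\beta_\tau$. At each point of $h_\tau=0$ it is a non-zero multiple of $dh_\tau$, and at $\tau$ it equals $-c_\tau\,dh_\tau$.
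\end{enumerate}
\end{lemma}
\begin{proof}
We evaluate all sections at $P$. The velocity $\dot P_{ij}$ in the direction $w$ satisfies $ds_i(\dot P_{ij})=-w_i$ and $ds_j(\dot P_{ij})=-w_j$. Hence,
\[
dh_\tau(w)=w_3+ds_3(\dot P_{12})=w_1+w_2+w_3,
\]
which is (i). The vector $\dot P_{12}-\dot P_{31}$ is tangent to $C_1$, and
\[
ds_2(\dot P_{12}-\dot P_{31})=-w_2-(w_1+w_3)=-dh_\tau(w).
\]
At $P$ we have $\omega_{v_1}=c_\tau v_1\,ds_2$. So the derivative of $\int_{Z_1}\omega_{v_1}$ is $-c_\tau v_1\,dh_\tau(w)$. The other two terms follow by cyclic symmetry, because $ds_1\wedge ds_2=ds_2\wedge ds_3=ds_3\wedge ds_1$. This proves (ii).

The form $\alpha_\tau$ vanishes at every point of the smooth hypersurface $h_\tau=0$ and is therefore divisible by $h_\tau$. Each point of this hypersurface is itself a triple point, and (ii) applied there gives (iii).
\end{proof}

\subsection{Rigid configurations}
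We fix a basis of $V$. Let $K_a$ be the algebraic closure of $\Q$ in $K$. It is dense in $K$. The next lemma is an infinitesimal form of von Staudt's construction.

\begin{lemma}\label{staudt}
Every finite subset $\Sigma_0\subset\P^g(K_a)$ lies in a finite subset $\Sigma\subset\P^g(K_a)$ with the following property. Each first order deformation of $\Sigma$ over $K'$ in which all collinear triples stay collinear is induced by a unique element of $\g\otimes K'$.
\end{lemma}
\begin{proof}
After a change of coordinates, $\Sigma_0$ lies in affine space. We start with the origin, the unit points $e_i$ and the points at infinity $\infty_i$ of the coordinate axes. In a deformation as in the statement, $e_i$ stays on the line through the origin and $\infty_i$. Hence, after subtracting a unique element of $\g\otimes K'$, these $2g+1$ points do not move. We now enlarge the set in such a way that no further point can move.

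Suppose that a point of $\Sigma$ is the intersection of two distinct lines, each spanned by two points of $\Sigma$. Then its deformation is the intersection of the deformed lines. Such intersections allow us to draw parallels in a coordinate plane, and hence to add and multiply on the first axis. Namely, in the plane of the first two axes consider the line through $(0,1)$ and $(x,0)$. Its parallel through $(y,1)$ meets the first axis in $x+y$, and its parallel through $(0,y)$ meets it in $xy$. The points $(y,1)$ and $(0,y)$ are themselves obtained from $(y,0)$ by parallels. These constructions are valid over the dual numbers.

Let $x$ be a coordinate of a point of $\Sigma_0$. We write a non-zero integral multiple $m$ of its minimal polynomial as $m_+-m_-$, where $m_\pm$ have non-negative integral coefficients. We adjoin $xe_1$ and all points used in the constructions of $m_+(x)$ and $m_-(x)$. The point $xe_1$ stays on its axis, with some velocity $\dot x$. Both constructions end in the same point, so $m'(x)\dot x=0$ and $\dot x=0$. Thus, none of the adjoined points moves.

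A parallel to the line through $e_1$ and $e_i$ gives $xe_i$. Finally, a sum $\sum_{i\in I}x_ie_i$ with $|I|\ge2$ is the intersection of two lines, each of which joins a shorter sum to one of the $\infty_i$. By induction we obtain all points of $\Sigma_0$.
\end{proof}

\begin{proposition}\label{rigid-prop}
Let $t\in|L|^r(K_a)$ have distinct entries. There are a longer tuple $\tilde t$ with distinct entries and a non-empty Zariski open set $G^\circ\subset G$ such that for all $\gamma\in G^\circ(K)$ the following holds. The tuple $\gamma\tilde t$ is a configuration, the orbit map is an immersion, and near $\gamma\tilde t$ the orbit is defined over $K'$ by equations
\[
h_{\kappa_1}=\dots=h_{\kappa_m}=0
\]
with independent differentials, where the $\kappa_i$ are linear triple points of $\gamma\tilde t$ over $K'$.
\end{proposition}
\begin{proof}
Let $\tilde t$ list the set $\Sigma$ of Lemma~\ref{staudt} for the entries of $t$. Let $G^\circ$ consist of those $\gamma$ for which all members of $\gamma\Sigma$ are smooth and any two of them meet transversally. It is non-empty by Bertini's theorem, since $G$ is transitive on pairs of distinct points of $|L|$. For $\gamma\in G^\circ(K)$ all intersection points are defined over $K'$.

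Consider a collinear triple with equations $s_1+s_2+s_3=0$. Each base point of its pencil gives a linear triple point $\kappa$, and $h_\kappa$ vanishes on the orbit. Suppose that a tangent vector $w$ is killed by $dh_\kappa$ for all these base points. Then $w_1+w_2+w_3$ vanishes on the base locus by Lemma~\ref{triangle-lemma}. The Koszul complex and $H^1(X,L^{-1})=0$ show that it is a linear combination of $s_1$ and $s_2$. This means that the triple stays collinear to first order.

By Lemma~\ref{staudt}, the common kernel of all $dh_\kappa$ is therefore the tangent space of the orbit. It remains to select a basis of the conormal space among them.
\end{proof}

\subsection{Balanced configurations}\label{balanced-subsection}
Linear triple points confine a configuration to an orbit of $G$. To fix its position in the orbit we use further triple points. In this subsection we assume $X(K)\ne\emptyset$, so that $X(K)$ is Zariski dense.

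Let $P\in X(K)$ and let $s\in V$ vanish to order two at $P$. For general $s_1,s_2\in V$ vanishing at $P$, the sections $s_1$, $s_2$ and $s-s_1-s_2$ define a triple point $\tau$ with $\nu(\tau)=\nu_u(s)(P)$. Hence, there are triple points $\tau_1,\dots,\tau_n$ over $K$ for which
\[
\ev:H^0(X,\cN)\to K^n,\qquad\nu\mapsto(\nu(\tau_1),\dots,\nu(\tau_n))
\]
is injective. We arrange that each of them occurs twice in the list, and we abbreviate $h_i$, $c_i$, $\beta_i$ for $h_{\tau_i}$, $c_{\tau_i}$, $\beta_{\tau_i}$.

Let $a_0$ be an arbitrary flow on some further configuration, possibly the empty one. Let $t^0$ be this configuration followed by the $3n$ curves of the $\tau_i$, each with its own index. For $b=(b_0,\dots,b_n)\in\Q^{n+1}$ we put
\[
a(b):=b_0a_0+\sum_{i=1}^nb_i\Delta_{\tau_i}.
\]
The form $\alpha_{a(b)}$ is linear in $b$, so it is also defined for $b\in K^{n+1}$. Evaluating it at $t$ on the vector fields given by $\g$, we obtain an element $\mu(t,b)\in\g^\vee$.

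We choose $b^0\in\Q^{n+1}$ with $b^0_0=0$ such that the bilinear form
\[
q(x,y):=\sum_{i=1}^nb^0_ic_ix_iy_i
\]
is non-degenerate on $K^n$ and on $\ev(\g)$. This is possible because both determinants are non-zero polynomials in the $b_i^0$. Let $h:=(h_1,\dots,h_n)$. It is a submersion, since its components depend on disjoint sets of variables. By Lemma~\ref{triangle-lemma} we have $\mu(t^0,b^0)=0$, and the derivative at this point in a direction $w$ is
\begin{equation}\label{dmu}
d\mu(w)(x)=-q\big(dh(w),\ev(x)\big)\qquad\text{for }x\in\g.
\end{equation}
In particular, the derivative of $\mu$ along the orbit is an isomorphism $\g\to\g^\vee$. Let $\cU$ be a neighbourhood of $(t^0,b^0)$ on which this remains true and on which the restrictions of the $\beta_i$ to $\g$ span $\g^\vee$.

\begin{definition}
We call $(t,b)\in\cU$ \emph{balanced} if $b\in\Q^{n+1}$, $\mu(t,b)=0$ and $h_i(t)\ne0$ for $1\le i\le n$.
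\end{definition}

\begin{lemma}\label{balanced-lemma}
Near $t^0$ the equation $\mu(t,b^0)=0$ defines a submanifold $\cB$, and $dh$ maps $T_{t^0}\cB$ onto $\ev(\g)^\perp$. The points $t$ for which $(t,b^0)$ is balanced are dense in $\cB$ near $t^0$. Moreover, there are balanced pairs with $b_0\ne0$ arbitrarily close to $(t^0,b^0)$.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{dmu}. No standard basis vector of $K^n$ lies in $\ev(\g)$, because each triple point occurs twice. Hence, no coordinate vanishes identically on $\ev(\g)^\perp$, and each $h_i$ has non-zero differential on $\cB$. This gives the density. For the last assertion, start with a balanced pair $(t,b^0)$ and replace $b_0=0$ by a small non-zero rational number. By the implicit function theorem we can move $t$ slightly in its orbit to restore $\mu=0$.
\end{proof}

\begin{theorem}\label{existence-thm}
Let $(t,b)$ be balanced. Then there are balanced pairs $(t',b')$ with $b_0'=b_0$ arbitrarily close to $(t,b)$ with the following property. There exist a configuration $\hat t$ of distinct curves extending $t'$, linear triple points $\kappa_1,\dots,\kappa_m$ of $\hat t$ over $K'$ and an analytic arc $\ep\mapsto t(\ep)$ over $K'$ with $t(0)=\hat t$, such that for all sufficiently small $\ep\in\Q^\times$ the form of the flow
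\[
a_\ep:=a(b')+\frac1\ep\sum_{i=1}^m\Delta_{\kappa_i}
\]
vanishes at $t(\ep)$.
\end{theorem}
\begin{proof}
We approximate $t$ by a configuration $t_1$ with distinct entries and coordinates in $K_a$. Let $\tilde t_1$ and $G^\circ$ be given by Proposition~\ref{rigid-prop}. By the implicit function theorem there is an element $\gamma(b')\in G(K)$ close to $1$, analytic in $b'$ near $b$, with
\[
\mu\big(\gamma(b')t_1,b'\big)=0.
\]
We keep $b_0'=b_0$. For $i\geq1$, the partial derivative of $\mu$ with respect to $b_i$ is the restriction of $h_i\beta_i$ to $\g$. These derivatives span $\g^\vee$ because the $h_i$ do not vanish near $t$. Hence, $b'\mapsto\gamma(b')$ is a submersion. A non-zero regular function on $G$ which vanishes outside of $G^\circ$ therefore pulls back to a non-zero power series. Such a series cannot vanish at all rational points of a neighbourhood of $b$. So we find rational $b'$ arbitrarily close to $b$ with $\gamma(b')\in G^\circ$. We put $t':=\gamma(b')t_1$ and $\hat t:=\gamma(b')\tilde t_1$.

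Let $\kappa_1,\dots,\kappa_m$ be as in Proposition~\ref{rigid-prop}. We complete the functions $x_i:=h_{\kappa_i}$ to local coordinates $(x,y)$ centered at $\hat t$, so that the orbit is given by $x=0$. We write
\[
\alpha_{a(b')}=\sum_iA_i\,dx_i+\sum_jB_j\,dy_j.
\]
Since $(t',b')$ is balanced, we have $B(0,0)=0$, and $\partial B/\partial y$ is invertible at the origin. After the substitution $x=\ep z$, the equation $\alpha_{a_\ep}=0$ reads
\begin{equation}\label{penalty}
\alpha_{a(b')}(\ep z,y)+\sum_{i=1}^mz_i\,\beta_{\kappa_i}(\ep z,y)=0.
\end{equation}
This equation is analytic at $\ep=0$. By Lemma~\ref{triangle-lemma} we have $\beta_{\kappa_i}(0,y)=u_i(y)\,dx_i$ with $u_i(0)\ne0$. Hence, for $\ep=0$ equation \eqref{penalty} becomes
\[
A_i(0,y)+z_iu_i(y)=0\qquad\text{and}\qquad B(0,y)=0.
\]
This system has the solution $y=0$, $z_i=-A_i(0,0)/u_i(0)$, at which its Jacobian with respect to $(z,y)$ is block triangular and invertible. The implicit function theorem gives an analytic solution $(z(\ep),y(\ep))$ of \eqref{penalty}, and we take $t(\ep):=(\ep z(\ep),y(\ep))$.
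\end{proof}

We write $\xi_\ep:=\xi(a_\ep,t(\ep))$ for the cycles over $K'$ which result from Theorem~\ref{existence-thm} and Lemma~\ref{zero-cycle}.

\section{Boundaries and regulators}\label{reg-section}

For each triple point $\tau=(C_1,C_2,C_3,P)$ we choose a rigid open bidisc $U_\tau$ around $P$, with coordinates $s_1,s_2$ and equal radii. We take it so small that it lies in one of the $U_u$ and, in the case of good reduction, reduces to a single point of $X_0$. If it is small enough, then for all $t$ close to $\tau$ each of the three curves meets $U_\tau$ in an open disc, and this disc contains the support of $Z_j$.

We call the triangle $\Delta_\tau$ \emph{small} at $t$ if $t$ lies in a suitable neighbourhood of $\tau$ on which this holds. The neighbourhood depends on $\tau$ only and will be shrunk once more in the proof of Proposition~\ref{reg-prop}. We take $\cU$ so small that all $\Delta_{\tau_i}$ are small on it. Since $t(\ep)$ tends to $\hat t$, all triangles of $a_\ep$ are then small once $\ep$ is sufficiently small.

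\subsection{The boundary}

\begin{lemma}\label{boundary-lemma}
Assume that $X$ has good reduction. Let $C$ be a smooth member of $|L|$ over $K'$ and $f$ a rational function on $C$. Suppose that $\div(f)=Z+Z'$, where $Z'$ is a sum of divisors of degree zero, each supported in an open disc of $C$ which reduces to a point of $X_0$. Let $\delta$ be the class of the vertical part of the divisor of $f$ on the closure of $C$.
\begin{enumerate}[(i)]
\item If $Z=0$, or if the reduction of $C$ is smooth, then $\delta\in\Q L_0$.
\item Suppose that $C$ reduces to the union of two smooth very ample curves $A_1$ and $A_2$ which meet transversally. Suppose that $Z$ is a non-zero multiple of $P_1-P_2$, where $P_i$ reduces to a point of $A_i$ outside of $A_1\cap A_2$. Then $\delta\in\Q^\times A_1+\Q L_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The components of the special fibre of the normalized closure define a finite set $S$ of points of the Berkovich curve of $C$. The class $\delta$ depends linearly on the values of $\log|f|$ on $S$, and it lies in $\Q L_0$ if these values agree. This settles the case of smooth reduction.

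Let $\Gamma$ be the smallest skeleton containing $S$, taken over a completed algebraic closure. The given discs are disjoint from the minimal skeleton and from $S$, and hence from $\Gamma$. So each of them retracts to a single point, and $Z'$ retracts to zero. By the slope formula (cf.~\cite[Theorem~5.15]{BPR}), the Laplacian of $\log|f|$ on $\Gamma$ is, up to sign, the retraction of $Z$.

If $Z=0$, it follows that $\log|f|$ is constant on $\Gamma$. In case (ii), the graph $\Gamma$ consists of the two vertices for $A_1$ and $A_2$ and of edges joining them. The function is linear on the edges and its Laplacian is non-zero. Hence, its values at the two vertices differ.
\end{proof}

\begin{theorem}\label{boundary-thm}
If $X$ has good reduction, then $\partial:\CH^2(X,1)\to\Pic(X_0)$ has finite cokernel.
\end{theorem}
\begin{proof}
The group $\Pic(X_0)$ is generated by finitely many very ample classes. Let $A$ be one of them. It suffices to show that $A$ lies in the image of $\partial\otimes\Q$ over some finite extension of $K$, since we can then take the norm.

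We choose $L$ such that $L_0-A$ is very ample and all sections of $L_0$ lift to $\X$. After an unramified extension, Bertini's theorem provides smooth curves $A_1\in|A|$, $A_2\in|L_0-A|$ and $A_3\in|L_0|$ whose union has normal crossings and whose intersection points are rational. We lift $A_1+A_2$ and $A_3$ to smooth members $C$ and $C'$ of $|L|$. By Hensel's lemma they meet transversally at rational points $P_1$ and $P_2$ such that $P_i$ reduces to a point of $A_i\cap A_3$. Let $a_0$ be the flow with divisor $P_1-P_2$ on $C$ and $P_2-P_1$ on $C'$.

We apply Subsection~\ref{balanced-subsection} to this flow. By Lemma~\ref{balanced-lemma} and Theorem~\ref{existence-thm} we obtain cycles $\xi_\ep$ with $b_0\neq0$ in which $C$, $C'$, $P_1$ and $P_2$ have moved so little that their reductions are unchanged. Lemma~\ref{boundary-lemma}~(ii) applies to the first curve and Lemma~\ref{boundary-lemma}~(i) to all others. Hence, $\partial\xi_\ep\in\Q^\times A+\Q L_0$. Since $L_0$ is the boundary of a decomposable cycle, the claim follows.
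\end{proof}

\subsection{The regulator of a sum of small triangles}
For the rest of this section the reduction of $X$ is arbitrary. We put $W:=H^2(\Xb,\Q_p(2))_\pr$, so that $H^2(\Xb,\Q_p(2))=\Q_p(1)\oplus W$. By Poincar\'e duality we have
\[
D:=D_\dR(W)/F^0=\big(F^1H^2_\dR(X)_\pr\big)^\vee.
\]

A class $\theta\in F^1H^2_\dR(X)_\pr$ is given by a cocycle of $1$-forms $\theta_{uu'}$ and by $2$-forms $\theta_u$ with $d\theta_{uu'}=\theta_{u'}-\theta_u$. By \eqref{normal-seq} we may assume $\theta_{uu'}=\iota_{\zeta_{uu'}}\sigma$, where the $\zeta_{uu'}$ belong to local lifts $\nu_u$ of a section $\nu^\theta\in H^0(X,\cN)$. We make these choices linearly in $\theta$. For $\theta=\sigma$ we take $\nu_u=0$ and $\theta_u=\sigma$.

On a smooth curve $C_j=\div(s_j)$ we define the local $1$-forms $\eta_{j,u}:=\omega_{\nu_u(s_j)}$. For a vector field $\zeta$ we have $ds_j(\zeta)\,\sigma=ds_j\wedge\iota_\zeta\sigma$. Therefore,
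\begin{equation}\label{eta-cocycle}
\eta_{j,u'}-\eta_{j,u}=\theta_{uu'}|_{C_j}.
\end{equation}
Now let $\Delta_\tau$ be small at $t$ and $U_\tau\subset U_u$. We write $\theta_u=d\lambda$ on $U_\tau$ and define the \emph{integral over the triangle} by
\[
I_\tau(t)(\theta):=\sum_{j=1}^3\int_{Z_j}(\eta_{j,u}-\lambda),
\]
where we integrate term by term. This is independent of $\lambda$, and $I_\tau$ is an analytic function of $t$ with values in $D\otimes K'$.

\begin{lemma}\label{I-lemma}
The function $I_\tau$ vanishes at $\tau$, and there we have $dI_\tau(\theta)=-c_\tau\nu^\theta(\tau)\,dh_\tau$. In particular, it vanishes to second order if $\tau$ is linear. Furthermore, $I_\tau(\sigma)=-\frac12c_\tau h_\tau^2$ up to terms of third order.
\end{lemma}
\begin{proof}
The three sides of the triangle add up to zero, so $\lambda$ does not contribute to first order. The first assertion now follows from Lemma~\ref{triangle-lemma}~(ii). In the coordinates $(s_1(t),s_2(t))$, the vertices $P_{12},P_{23},P_{31}$ are $(0,0)$, $(h_\tau,0)$ and $(0,h_\tau)$ to first order. If $d\lambda=\sigma$, the integral of $\lambda$ around the triangle is therefore $\frac12c_\tau h_\tau^2$ up to terms of third order.
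\end{proof}

\begin{proposition}\label{reg-prop}
Let $t$ be a configuration of distinct curves over $K'$, and let $a=\sum b_\tau\Delta_\tau$ be a sum of small triangles whose form vanishes at $t$. Then the component of $\reg_p\xi(a,t)$ in $H^1(K',W)$ is
\[
\pm\exp\Big(\sum b_\tau I_\tau(t)\Big).
\]
\end{proposition}
\begin{proof}
Restriction to a finite extension is injective on $H^1$ and commutes with $\exp$. We may therefore extend the field during the proof.

We first describe the regulator as an extension. Let $Y$ be the simplicial curve formed by the $C_j$ and the edges of the triangles. Let $M$ be the second cohomology of $X$ relative to $Y$, that is, of the total complex
\[
R\Gamma(\Xb,\Q_p)\to\bigoplus_jR\Gamma(\overline{C}_j,\Q_p)\to\bigoplus_{\text{edges}}\Q_p.
\]
It is a de Rham representation and fits into an exact sequence
\[
0\to H^1(\overline Y,\Q_p)\to M\to H^2(\Xb,\Q_p)_\pr\to0.
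\]
The flow $a$ is a linear form on the first cohomology of the graph of $Y$. This is a subspace of $H^1(\overline Y,\Q_p)$ with quotient $\bigoplus H^1(\overline C_j,\Q_p)$. The rational Tate modules of the Jacobians have no Galois invariants. Hence, $a$ has at most one Galois invariant extension $\tilde a$ to $H^1(\overline Y,\Q_p)$. It has one since the $[Z_j]$ are torsion, and $\tilde a$ maps to the homology class of $\xi(a,t)$ on $\bigcup\overline C_j$. By the description of Abel--Jacobi maps through extensions (cf.~\cite[Section~9]{Ja}), the class in question is, up to sign, that of the dual of the pushout of $M$ along $\tilde a$.

Next, we consider a single triangle. Let $M^\tau_t$ be defined like $M$, but using only its three curves and three edges. For $t$ near $\tau$ these form a diagram of smooth proper families, also along $h_\tau=0$. Hence, $M^\tau$ is a de Rham local system. We restrict de Rham cohomology to the diagram consisting of $U_\tau$, the three discs and the three points. By the Poincar\'e lemma, its second cohomology is the first cohomology of a triangle, with the trivial connection. We obtain a horizontal linear form $r_\tau$ on $D_\dR(M^\tau)$.

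At $t=\tau$ the form $r_\tau$ is the restriction to the diagram in which every space is replaced by the point $P$. So it comes from a Galois equivariant map $M^\tau_\tau\to\Q_p$. By Theorem~\ref{shimizu}, for all $t$ close to $\tau$ it is induced by a morphism of $(\varphi,N)$-modules $D_\st(M^\tau_t)\to D_\st(\Q_p)$. We include this closeness in the definition of a small triangle. We also require that along its sides abelian integrals agree with termwise integrals.

Finally, we pull back along the maps $M\to M^\tau_t$ and put $r:=\sum b_\tau r_\tau$. This is a morphism of $(\varphi,N)$-modules which extends $a$. On $F^1H^1_\dR(Y)=\bigoplus H^0(C_j,\Omega^1_{C_j})$ it equals $\pm\alpha_a(t)=0$. Hence, its restriction to $H^1(\overline Y,\Q_p)$ respects the filtrations as well. It thus comes from a Galois invariant linear form, which must be $\tilde a$. So $r$ factors through the pushout and gives a Frobenius invariant lift of $1$ in the dual extension. A lift $r_F\in F^0$ annihilates $F^1$. By Subsection~\ref{hodge-subsection}, the class is therefore $\pm\exp$ of the linear form $\theta\mapsto r(\tilde\theta)$, where $\tilde\theta\in F^1D_\dR(M)$ is any lift of $\theta$. By \eqref{eta-cocycle} we may take $\tilde\theta=(\theta_{uu'},\theta_u,\eta_{j,u})$. For this lift $r_\tau(\tilde\theta)$ is $I_\tau(t)(\theta)$, up to a sign which does not depend on $\tau$.
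\end{proof}

\subsection{The image of the regulator}

\begin{theorem}\label{He-thm}
For every K3 surface $X$ over $K$, the image of $\reg_p$ contains the subspace $H^1_e\big(K,H^2(\Xb,\Q_p(2))\big)$. If $X$ has good reduction, this subspace already lies in the $\Q_p$-span of the regulators of cycles with zero boundary.
\end{theorem}
\begin{proof}
By taking norms we may assume $X(K)\ne\emptyset$. The cycles $L\otimes x$ with $x\in\O_K^\times$ have zero boundary, and their regulators span $H^1_e(K,\Q_p(1))$. So it remains to treat $W$.

Let $R\subset D\otimes K'$ be the $\Q_p$-span of all vectors $\sum b_\tau I_\tau(t)$ which occur in Proposition~\ref{reg-prop}. It is closed, being a subspace of finite dimension. We claim that $D\subset R$. Granting this, the norms from $K'$ to $K$ of the corresponding cycles span a space of regulators whose projection to $H^1(K,W)$ contains $\exp(D)$. The regulators of the cycles $L\otimes x$ with $x\in K^\times$ span $H^1(K,\Q_p(1))$, and the first assertion follows.

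In the case of good reduction, these cycles have boundary in $\Q L_0$ by Lemma~\ref{boundary-lemma}. After adding a multiple of some $L\otimes x$ the boundary is zero. The component of the regulator in $H^1(K,\Q_p(1))$ is a multiple of the Kummer class of the element of $K^\times\otimes\Q$ obtained by intersecting with $L$ and pushing forward. The valuation of this element is the degree of the boundary, so the component lies in $H^1_e$. This gives the second assertion.

To prove the claim, we use Subsection~\ref{balanced-subsection} with the empty flow $a_0$ and consider the analytic map
\[
\Phi:\cB\to D,\qquad\Phi(t):=\sum_{i=1}^nb_i^0I_{\tau_i}(t).
\]
Let $(t,b^0)$ be balanced. By Theorem~\ref{existence-thm} we have
\[
\sum_{i=1}^nb_i'I_{\tau_i}(t(\ep))+\frac1\ep\sum_{i=1}^mI_{\kappa_i}(t(\ep))\in R.
\]
The $\kappa_i$ are linear, so $I_{\kappa_i}(t(\ep))=O(\ep^2)$ by Lemma~\ref{I-lemma}. We first let $\ep$ tend to $0$ and then let $(t',b')$ tend to $(t,b^0)$. This shows $\Phi(t)\in R$. By Lemma~\ref{balanced-lemma}, the same holds for all $t\in\cB$ near $t^0$.

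The derivative of $\Phi$ at $t^0$ in a direction $w\in T_{t^0}\cB$ is a limit of rational multiples of values of $\Phi$. Hence, it lies in $R$. By Lemma~\ref{I-lemma} it is the linear form
\[
\theta\mapsto-q\big(dh(w),\ev(\nu^\theta)\big).
\]
Here, $dh(w)$ runs through $\ev(\g)^\perp$. Since $\ev$ is injective and $q$ is non-degenerate, we obtain all linear forms on $H^0(X,\cN)/\g=H^1(X,\Omega^1_X)_\pr$. In other words, $R$ contains the hyperplane of $D$ which annihilates $\sigma$.

Finally, the quadratic term of $t\mapsto\Phi(t)(\sigma)$ at $t^0$ is $-\frac12q(dh,dh)$. It does not vanish on $T_{t^0}\cB$, because $q$ is non-degenerate on the non-zero space $\ev(\g)^\perp$. Hence, this analytic function is not constant near $t^0$, and its values contain an open subset of $K$. They span $K$ over $\Q_p$, which proves $D\subset R$.
\end{proof}

\section{Finiteness of torsion}\label{torsion-section}

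For a K3 surface $X$ with good reduction, let $\rho$ be the rank of $\Pic(X_0)$. The Tate conjecture holds for K3 surfaces over all finite fields (cf.~\cite{MP}, \cite{KMP}, \cite{IIK} and the references there). Thus, $\rho$ is the dimension of the Frobenius invariants in $H^2(\overline{X}_0,\Q_\ell(1))$ for $\ell\neq p$, and it is also the multiplicity of the eigenvalue $1$. By \cite{KM} the multiplicity is the same in crystalline cohomology.

\begin{theorem}\label{Hg-thm}
Let $X$ have good reduction. Then $\reg_\ell$ is surjective for $\ell\ne p$, and the image of $\reg_p$ is $H^1_g\big(K,H^2(\Xb,\Q_p(2))\big)$.
\end{theorem}
\begin{proof}
We first show that $\partial\otimes\Q_\ell$ factors through the image of $\reg_\ell$ for every prime $\ell$. Let $\xi\in\CH^2(X,1)\otimes\Z_\ell$ have zero regulator. After passing to a multiple, its class in $H^3(X,\Z_\ell(2))$ vanishes. By \eqref{bloch-seq} it is then divisible by every power of $\ell$. The same holds for its boundary in $\Pic(X_0)\otimes\Z_\ell$, which is therefore zero.

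Put $H_\ell:=H^2(\Xb,\Q_\ell(2))$. For $\ell\ne p$, it has no invariants for reasons of weight. By local duality and the Euler characteristic formula, $H^1(K,H_\ell)$ has dimension $\rho$. The image of $\reg_\ell$ has dimension at least $\rho$ by Theorem~\ref{boundary-thm}.

The image of $\reg_p$ lies in $H^1_g$ by \cite[Theorem~B]{NN}. For reasons of weight we have $D_\cris(H_p)^{\varphi=1}=0$. Hence, \cite[Proposition~3.8 and Corollary~3.8.4]{BK} give $H^1_e=H^1_f$ and
\[
\dim H^1_g/H^1_e=\dim_{\Q_p}D_\cris(H_p(-1))^{\varphi=1}\le\rho.
\]
The image of $\reg_p$ maps onto $\Pic(X_0)\otimes\Q_p$ by Theorem~\ref{boundary-thm}, and the kernel of this map contains $H^1_e$ by Theorem~\ref{He-thm}. Comparing dimensions finishes the proof.
\end{proof}

We now use three results of Saito and Sato on a smooth projective geometrically connected surface $S$ over $K$ with good reduction $S_0$. Let $A_0(S)\subset\CH_0(S)$ be the subgroup of degree zero.
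\begin{enumerate}[(a)]
\item The group $A_0(S)$ is the direct sum of a finite group and a group which is divisible by all integers prime to $p$ (cf.~\cite[Theorem~0.3]{SSfin}).
\item For $n$ prime to $p$, specialization induces an isomorphism $\CH_0(S)/n\to\CH_0(S_0)/n$ (cf.~\cite[Corollary~0.10]{SSfin}).
\item If $p\ge5$ and the image of $\reg_p$ is $H^1_g$, then the $p$-primary torsion of $\CH_0(S)$ is finite (cf.~\cite[Theorem~3.1.1]{SSreg}).
\end{enumerate}

\begin{theorem}\label{torsion-thm}
Let $X$ be a K3 surface over $K$ with good reduction. Then $\CH_0(X)$ has no torsion prime to $p$. If $p\ge5$, its torsion subgroup is finite.
\end{theorem}
\begin{proof}
Let $\ell\ne p$. By Theorem~\ref{Hg-thm}, the subgroup $\CH^2(X,1)\otimes\Q_\ell/\Z_\ell$ of the cofinitely generated group $H^3(X,\Q_\ell/\Z_\ell(2))$ has full corank, and hence finite index. By \eqref{bloch-seq}, the $\ell$-primary torsion of $\CH_0(X)$ is finite.

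Since $X_0$ is geometrically simply connected, unramified class field theory gives $\CH_0(X_0)\cong\Z$ (cf.~\cite{KS}). So $A_0(X)$ is divisible by $\ell$ by (b). Its $\ell$-primary torsion is thus finite and divisible, hence zero. The last assertion follows from Theorem~\ref{Hg-thm} and (c).
\end{proof}

\begin{corollary}\label{abelian-coro}
Let $p\ge5$, and let $S$ be a K3 surface or an abelian surface over $K$ which has good reduction over a finite extension. Then the torsion subgroup of $\CH_0(S)$ is finite.
\end{corollary}
\begin{proof}
The kernel of the base change to an extension of degree $n$ lies in $\CH_0(S)[n]$, which is finite by \eqref{bloch-seq}. So we may assume good reduction, and only the case of an abelian surface is left.

Since $p$ is odd, the Kummer surface $X$ of $S$ has good reduction. Pulling back to the blow-up of $S$ in its points of order dividing $2$ and pushing down to $S$ maps $H^2(\Xb,\Q_\ell(2))$ onto $H^2(\overline S,\Q_\ell(2))$. This surjection has a Galois equivariant splitting and is compatible with the regulators. Hence, Theorem~\ref{Hg-thm} holds for $S$. The $p$-primary torsion is then finite by (c).

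For $\ell\ne p$ we have $H^3(S,\Q_\ell(2))=H^1\big(K,H^2(\overline S,\Q_\ell(2))\big)$ for reasons of weight. As in the proof of Theorem~\ref{torsion-thm}, the $\ell$-primary torsion is finite. Thus, the divisible summand in (a) has no torsion prime to $p$, and the corollary follows.
\end{proof}

\end{document}
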